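\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\def\V{\mathscr{V}}
\def\B{\mathscr{B}}
\def\J{\mathscr{J}}
\def\G{\mathcal{G}}
\def\g{\mathfrak{g}}
\def\e{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{A power saving in the number of Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $\delta>0$ such that, for large $n$, the space of Vassiliev knot invariants of degree at most $n$ has dimension at most $n^{(1-\delta)n}$. Earlier upper bounds improve on $n!$ only by an exponential factor. The same estimate holds for links, string links and homology spheres.
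\end{abstract}

\maketitle

\section*{Introduction}

A real valued knot invariant extends to knots with double points by the rule that its value at a double point is the difference of its values at the positive and the negative crossing. It is a {\em Vassiliev invariant of degree $\le n$} if it vanishes on all knots with more than $n$ double points. Such invariants form a finite dimensional space $\V_n$.

The subject of this paper is the size of $\V_n$. By \cite{GPV}, each of its elements is given by a Gauss diagram formula, that is, by a weighted count of subdiagrams with at most $n$ arrows. Chmutov and Polyak \cite{CP} found such formulas for the coefficients of the HOMFLYPT polynomial. This accounts for about $n/2$ invariants of degree $n$, while there are more than $n!$ arrow diagrams from which formulas can be built. The question of how many invariants there really are is as old as the theory; see \cite[Section 2]{Oh} and \cite{CDM}.

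The exact answer is known for $n\le12$ \cite{BN,Kn}. The number of primitive invariants grows faster than $e^{c\sqrt n}$ for every $c<\pi\sqrt{2/3}$ \cite{Da}. From above, $\dim\V_n/\V_{n-1}$ was estimated by $(n-1)!$ by Chmutov and Duzhin \cite{CD}, by $(n-2)!/2$ by Ng \cite{Ng}, by $n!/1.1^n$ by Stoimenow \cite{St}, and by $n!/(2\log2+o(1))^n$ by Bollob\'as and Riordan \cite{BRi}. The best bound known to us is $O\bigl(\sqrt n\,(6/\pi^2)^n\,n!\bigr)$, due to Zagier \cite{Za}. All of these have the form $n^{n}e^{O(n)}$. We lower the exponent itself: there is an absolute constant $\delta>0$ such that
$$\dim\V_n\le n^{(1-\delta)n}\qquad\text{for all large } n .$$

We work with Jacobi diagrams. Diagrams with many short cycles are rare, so the difficulty lies with diagrams of large girth. Modulo diagrams with shorter cycles, the edges leaving a shortest cycle may be permuted freely. We show that two nearby shortest cycles satisfy a much stronger relation, which exchanges edges between them. A large diagram without small dense pieces contains a whole network of such pairs, and the relations of the network leave only a very small quotient.

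Several ingredients come from elsewhere. Encoding the legs of a graph with few loops by polynomials is a standard device; see for instance \cite{MO,Kup}. Imposing a local constraint at each vertex of a graph of large girth is Tanner's construction of codes \cite{Ta}. The use of random walks to find a graph of large girth inside an expander is in the spirit of \cite{Kun}.

Section \ref{s:diagrams} fixes the notation, and Section \ref{s:count} explains how we count diagrams assembled from given pieces. The relation between two cycles is proved in Section \ref{s:two}, and its effect on a network of cycles is estimated in Section \ref{s:many}. In Section \ref{s:find} we construct the networks. The main result, Theorem \ref{th:main}, is proved in Section \ref{s:result}. Section \ref{s:other} treats links and homology spheres.

\section{Jacobi diagrams and fragments}\label{s:diagrams}

A {\em Jacobi diagram of degree $n$} is a graph with $2n$ vertices, each univalent or trivalent, with a cyclic order of the half-edges at every trivalent vertex. Let $\B_n$ be the real vector space spanned by these diagrams modulo the AS and IHX relations. We allow components without univalent vertices. An invariant of degree $n$ is determined, modulo $\V_{n-1}$, by its weight system, and the space of chord diagrams modulo the four-term relation is isomorphic to the part of $\B_n$ in which every component has a univalent vertex \cite{BN}. Hence
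\begin{equation}\label{eq:VB}
\dim\V_n/\V_{n-1}\le\dim\B_n .
\end{equation}

\begin{defn}
A {\em fragment} is a graph all of whose vertices are trivalent and cyclically ordered, and in which some half-edges are left free. The free half-edges are labelled and are called {\em legs}; they are not counted as edges. The {\em excess} of a fragment with $v$ vertices and $e$ edges is $e-\frac54v$. We write $\J(v,\Lambda)$ for the space spanned by the fragments with $v$ vertices and set of legs $\Lambda$, modulo AS and IHX.
\end{defn}

Loops, multiple edges and disconnected graphs are allowed. All the fragments in $\J(v,\Lambda)$ have the same excess. Any set of vertices of a fragment spans a fragment, and removing $b$ vertices lowers the excess by at most $3b$.

Three parameters will be chosen, in this order: a small absolute constant $c_1>0$ (Section \ref{s:find}), a large absolute constant $\ell_0$, and the degree $n$, which is assumed to be sufficiently large. The letter $C$ denotes constants independent of $n$. Logarithms are natural.

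\section{Counting gluings}\label{s:count}

We shall assemble Jacobi diagrams from linear combinations of graphs with free half-edges. The combinations with $\mu$ labelled free half-edges form modules over the symmetric group $S_\mu$, and the following quantity measures how much such a module can contribute.

Let $U$ be a superspace of dimension $(N|N)$, where $N=\lceil\sqrt{6n}\,\rceil$. The {\em size} of an $S_\mu$-module $X$ is
$$\|X\|=\dim\bigl(X\otimes_{S_\mu}U^{\otimes\mu}\bigr)=\sum_\lambda m_\lambda(X)\dim S_\lambda(U).$$
Here $m_\lambda(X)$ is the multiplicity of the irreducible module $\lambda$, whose dimension we denote by $f^\lambda$, and $S_\lambda$ is the Schur functor. Size is additive in direct sums and does not increase under passing to a quotient. It is multiplicative under the induction product, which corresponds to the disjoint union of graphs.

\begin{lem}\label{l:size}
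{\rm(i)} Let $X$ be a module of combinations of uni-trivalent graphs with $2n$ vertices and $\mu$ free half-edges. The diagrams obtained from elements of $X$ by joining the free half-edges in pairs span a subspace of $\B_n$ of dimension at most $\|X\|$.

{\rm(ii)} The labellings of the union of $k$ copies of a graph with $p$ free half-edges span a module of size at most $\binom{(2N)^p+k-1}{k}$.

{\rm(iii)} If $m\le2n$ and $X$ is a submodule of a transitive permutation module of $S_m$, then $\|X\|\le(Cn/m)^{m/2}\sqrt{\dim X}$.
\end{lem}

\begin{proof}
(i) The subspace is a quotient of the tensor product over $S_\mu$ of $X$ and the permutation module on perfect matchings. The latter is multiplicity free \cite[VII.2]{Ma}, so the dimension is at most $\sum m_\lambda(X)$. By the hook theorem \cite{BRe}, $S_\lambda(U)\ne0$ whenever $\lambda_{N+1}\le N$. This holds for all our $\lambda$, since $\mu\le6n\le N^2$.

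(ii) The space in the definition of size is spanned by multisets of $k$ words of length $p$ in a basis of $U$.

(iii) We have $m_\lambda(X)\le f^\lambda$ and $m_\lambda(X)f^\lambda\le\dim X$, so $m_\lambda(X)\le\sqrt{\dim X}$. There are at most $2^m$ partitions of $m$, and
$$\sum_\lambda\bigl(\dim S_\lambda(U)\bigr)^2=\dim\operatorname{End}_{S_m}(U^{\otimes m})\le\binom{4N^2+m-1}{m}\le(Cn/m)^m .$$
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{ex}\label{ex:crude}
Take $v\le2n$ separate trivalent vertices and $u\le2n$ separate univalent ones. By (ii), the size of their module is at most
\begin{equation}\label{eq:loose}
(Cn^{3/2}/v)^v\cdot2^{u+2N}\le C^nn^{v/2},
\end{equation}
because $(n/v)^v\le e^n$. Together with (i) this gives the trivial bound $\dim\B_n\le C^nn^n$. So a trivalent vertex normally costs a factor $\sqrt n$, and we have to find pieces whose vertices cost less.
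\end{ex}

\section{Moving hairs between two cycles}\label{s:two}

\begin{defn}
A linear functional on $\J(v,\Lambda)$ has {\em girth $\ge\ell$} if it vanishes on every fragment containing a cycle of length less than $\ell$.
\end{defn}

Let $w$ be such a functional, with $\ell\ge4$, and put $K=\ell-2$. Let $O$ be a fragment in $\J(v,\Lambda)$ with $k$ chosen disjoint cycles of length $\ell$. At each vertex of these cycles one half-edge does not belong to the cycle; we call it a {\em hair}. Direct the cycles and, at the cost of a sign, give each of their vertices the cyclic order (incoming edge, hair, outgoing edge). On each cycle declare two hairs {\em fixed}. The remaining $m=Kk$ hairs are {\em movable}.

An {\em arrangement} $\sigma$ is a map from the movable hairs to the $k$ cycles which sends exactly $K$ hairs to each cycle. Let $O_\sigma$ be obtained from $O$ by reattaching every movable hair $h$ to the cycle $\sigma(h)$. A hair keeps whatever was at its other end. By IHX, exchanging two neighbouring hairs on a cycle changes the fragment by one in which this cycle has length $\ell-1$. Therefore
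$$F(\sigma)=w(O_\sigma)$$
does not depend on the order of the hairs along the cycles.

We regard the arrangements as part of the standard orthonormal basis of $(\R^k)^{\otimes m}$. They span a transitive permutation module $M$ of $S_m$, and $F\in M$. For two cycles $x,y$, let $E_{xy}$ be the matrix unit of $\mathfrak{gl}_k$ taking $y$ to $x$. It acts on the tensor power by moving one hair from $y$ to $x$ in all possible ways.

\begin{lem}\label{l:two}
Suppose that a fixed hair of $x$ is joined to a fixed hair of $y$ by a path with $r$ interior vertices, none of which lies on the $k$ cycles. Then $E_{xy}^{\,r+5}F=0$.
\end{lem}

\begin{proof}
Fix the positions of all the hairs except for $2K$ movable hairs shared by $x$ and $y$. Cut out the fragment formed by $x$, $y$ and the path. Its legs are these $2K$ hairs, the second fixed hairs $p$ of $x$ and $q$ of $y$, and the half-edges $z_1,\dots,z_r$ leaving the path. Then $w$ induces a functional of girth $\ge\ell$ on the fragments with the same legs and the same number of vertices. We denote it again by $w$.

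Let $\g$ be the free Lie algebra on these legs, modulo the monomials with a repeated generator. A Lie monomial is a rooted tree, and a product of Lie monomials is a row of trees, which can be grafted on a directed edge of a graph. By AS and IHX, this defines the grafting of any element of the enveloping algebra of $\g$. Given a graph with two loops decorated in this way, we apply $w$ to the part in which each leg occurs exactly once.

Let $\Theta(g_1,g_2,g_3)$ be the resulting value for the theta graph, with its three edges directed away from one vertex and decorated by $g_1,g_2,g_3$. The IHX relation at that vertex gives $\Theta(e^cg_1,e^cg_2,e^cg_3)=\Theta(g_1,g_2,g_3)$ for $c\in\g$. Put $d=\ell-1$ and consider the polynomial
$$\varphi(a,b)=\Theta(e^a,e^b,1),\qquad a,b\in\g .$$
A cycle of the theta graph carrying $i$ trees has length $i+2$. So $\varphi$ vanishes to order at least $d-1$ along $a=0$ and along $b=0$. The same is true along $a=b$. Indeed,
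$$\varphi(a,a+\e c)=\Theta\bigl(1,\ e^{-a}e^{a+\e c},\ e^{-a}\bigr),$$
and the coefficient of $\e^i$ in $e^{-a}e^{a+\e c}$ is a sum of products of at most $i$ elements of $\g$.

The three subspaces are linear, so the homogeneous part of $\varphi$ of degree $2d$ has the same vanishing orders. The polynomials of degree $2d$ in $(a,b)$ form a $GL_2$-module. It is a sum of copies of $\det^{d-s}\otimes S^{2s}(\R^2)$, the module of {\em spin} $s$. Each vanishing condition is a restriction on the weights of some maximal torus, so it holds in every copy separately. In a copy of spin $s$, the component of $\varphi$ is a binary form of degree $2s$, and the conditions say that it has three distinct zeros of order at least $s-1$. If $s\ge4$, then $3(s-1)>2s$ and the form is zero. So only spins $s\le3$ occur.

Let $D(a,b)$ be the value of the graph made of two loops joined by an edge, with $d$ copies of $a$ on the first loop and $d$ copies of $b$ on the second. By IHX at the joining edge, $D$ is a constant multiple of the part of $\varphi$ of bidegree $(d,d)$. It has weight zero and spins at most $3$. Thus
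\begin{equation}\label{eq:deg}
D(a,b+\tau a)\ \text{ has degree at most $3$ in $\tau$, for all } a,b\in\g .
\end{equation}

Now graft $z_1,\dots,z_r$ on the joining edge. By IHX they can be pushed onto the second loop, where they act on the trees as derivations. So the value $\widetilde D(a,b)$ of the new graph is, up to sign, the coefficient of $\e_1\cdots\e_r$ in $D(a,\gamma b)$, where $\e_i^2=0$ and $\gamma$ is the product of the operators $1+\e_i\ad z_i$ in a suitable order. Write
$$D\bigl(a,\gamma(b+\tau a)\bigr)=D\bigl(a,\ \gamma b+\tau a+\tau(\gamma-1)a\bigr)$$
and expand in the last summand, which can enter at most $r$ times. Property \eqref{eq:deg} passes to the derivatives of $D$ in its second argument. Hence $\widetilde D(a,b+\tau a)$ has degree at most $r+3$ in $\tau$.

Finally, let $a=\sum a_hh$ and $b=\sum b_hh$ be combinations of the $2K$ movable hairs. The coefficient of $\alpha\beta$ in $\widetilde D(a+\alpha p,b+\beta q)$ is a nonzero multiple of
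$$\widehat F(a,b)=\sum_\sigma F(\sigma)\prod_{\sigma(h)=x}a_h\prod_{\sigma(h)=y}b_h .$$
Since $b+\beta q+\tau a=(b+\beta q)+\tau(a+\alpha p)-\tau\alpha p$, the degree of $\widehat F(a,b+\tau a)$ in $\tau$ is at most $r+4$. The operator $\sum a_h\,\partial/\partial b_h$ corresponds to $E_{xy}$, and the lemma follows.
\end{proof}

\section{Moving hairs between many cycles}\label{s:many}

In this section and the next, $\ell_0\le\ell\le30\log n$, and
$$K=\ell-2,\qquad j=\ell^{40},\qquad s=\bigl\lfloor\sqrt K/20\bigr\rfloor-1,\qquad t=\bigl\lfloor c_1\log n/\log\ell\bigr\rfloor .$$

\begin{defn}
An {\em $\ell$-scheme} is a nonempty bipartite graph $\G$ with all vertex degrees between $j$ and $2j$ and with no cycle of length $\le2t$. We think of its $k$ edges as the $k$ cycles of Section \ref{s:two}. Let $W(\G)\subset M$ be the submodule of all $F$ such that $E_{xy}^{\,s+1}F=0$ whenever $x$ and $y$ are distinct edges with a common vertex.
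\end{defn}

We first look at the conditions imposed by a single vertex of $\G$.

\begin{lem}\label{l:cluster}
Let $j\le i\le2j$, and let $M_i$ be the span of the arrangements of $\mu=Ki$ hairs on $i$ cycles. Let $W_i\subset M_i$ be defined by $E_{xy}^{\,s+1}F=0$ for all $x\ne y$. Then every matrix entry of the orthogonal projection onto $W_i$ has absolute value at most $j^{-9\mu/10}$.
\end{lem}

\begin{proof}
Put $\e=1/400$, so that $s(s+1)\le\e K$. A vector $F\in W_i$ has weight zero and spins at most $s$ for the $\mathfrak{sl}_2$ of any pair $x,y$. Hence $\|E_{xy}F\|^2\le\e K\|F\|^2$. On $M_i$, the operator $E_{yx}E_{xy}$ equals $K$ plus the sum of all exchanges of a hair on $x$ with a hair on $y$. So the sum $T$ of all the transpositions in $S_\mu$ satisfies
$$\langle F,TF\rangle\le\Bigl(i\tbinom K2-\tbinom i2(1-\e)K\Bigr)\|F\|^2\le-\tfrac12(1-3\e)\,i^2K\,\|F\|^2 .$$

Let $\lambda$ occur in $W_i$, and let $h_1,h_2,\dots$ be its column heights. They are at most $i$, and their sum is $iK$. On the module $\lambda$, the element $T$ acts as the sum of the contents of the boxes, which is at least $-\frac12\sum h_a^2$. Therefore
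$$\sum_a h_a(i-h_a)\le3\e\,i^2K .$$
Call a column {\em long} if its height is at least $i/2$. There are at most $2K$ long columns, and the other columns contain at most $6\e\mu$ boxes.

A standard tableau of shape $\lambda$ is determined by the column of each letter lying in a long column and the row of each other letter. So $f^\lambda\le(2K+1)^\mu i^{6\e\mu}$. In a semistandard tableau each long column is a subset of $\{1,\dots,i\}$, so $\dim S_\lambda(\R^i)\le4^\mu i^{6\e\mu}$. Summing over at most $2^\mu$ shapes, and using $\dim M_i=\mu!/K!^i\ge(i/e)^\mu$, we obtain
$$\frac{\dim W_i}{\dim M_i}\le\bigl(8e(2K+1)\,i^{12\e-1}\bigr)^\mu\le j^{-9\mu/10}.$$
The projection commutes with $S_\mu$, which is transitive on arrangements. So all its diagonal entries equal this ratio. It is positive semidefinite, so the other entries are no larger in absolute value.
\end{proof}

\begin{prop}\label{p:many}
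For an $\ell$-scheme with $k$ edges, $\dim W(\G)\le k^mn^{-10c_1m}$, where $m=Kk$.
\end{prop}

\begin{proof}
For $\nu=1,2$, let $\Pi_\nu$ be the orthogonal projection of $M$ onto the vectors satisfying the conditions at the vertices on side $\nu$ of $\G$. These vertices partition the edges of $\G$ into groups. Split $M$ according to which hairs lie in which group. On each summand, $\Pi_\nu$ is a tensor product of projections from Lemma \ref{l:cluster}. Thus
$$|\Pi_\nu(\sigma,\sigma')|\le\prod_hA_\nu\bigl(\sigma(h),\sigma'(h)\bigr),$$
where $A_\nu(x,x')=j^{-9/10}$ if the edges $x$ and $x'$ have the same end on side $\nu$, and $A_\nu(x,x')=0$ otherwise.

Let $\Pi=\Pi_1\Pi_2\Pi_1\cdots$ and $A=A_1A_2A_1\cdots$, with $t$ factors each. The entries of $\Pi$ are bounded in the same way by products of entries of $A$. Since $\Pi$ fixes $W(\G)$ pointwise,
$$\dim W(\G)\le\sum_{\sigma,\sigma'}\Pi(\sigma,\sigma')^2\le k^m\Bigl(\max_x\sum_{x'}A(x,x')^2\Bigr)^m .$$
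Now $j^{9t/10}A(x,x')$ counts the walks of length $t$ in $\G$ which start at the end of $x$ on side $1$ and have $x'$ as their last edge. Two such walks together form a closed walk of length $2t$. A closed walk of this length runs over a tree. Exactly $t$ of its steps lead away from the starting point, each with at most $2j$ choices, and the other steps are forced. Hence
$$\sum_{x'}A(x,x')^2\le4^t(2j)^tj^{-9t/5}\le j^{-t/2}=\ell^{-20t}\le n^{-10c_1}.\qedhere$$
\end{proof}

\section{Schemes inside expanding fragments}\label{s:find}

For $i\ge1$ put $\kappa_i=\lceil n/(100\,i^3)\rceil$.

\begin{prop}\label{p:find}
Let $O$ be a fragment with at most $2n$ vertices, in which every set $S$ of at most $\sqrt n$ vertices is joined to its complement by at least $|S|/8$ edges. Suppose that $O$ contains $\kappa_\ell$ disjoint cycles of length $\ell$. Then one can choose some of these cycles, fix two hairs on each, and identify the chosen cycles with the edges of an $\ell$-scheme, so that any two edges with a common vertex satisfy the hypothesis of Lemma \ref{l:two} with $r+4\le s$.
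\end{prop}

\begin{proof}
{\em Centres.} As long as a ball in $O$ has at most $\sqrt n$ vertices, increasing its radius by one multiplies its size by at least $25/24$. Choose $\rho=\lceil C_1\log\ell\rceil$, with an absolute constant $C_1$, so that every ball of radius $\lfloor\rho/2\rfloor$ has at least $\ell^{50}$ vertices. Let $P$ be a maximal set of vertices at mutual distances greater than $\rho$. Then $|P|\le2n/\ell^{50}$. Assign to each vertex a nearest point of $P$, its {\em centre}, which lies within distance $\rho$. Let $Y(u,u')=1$ if $u$ and $u'$ have the same centre, and $Y(u,u')=0$ otherwise. The matrix $Y$ has norm at most $3^{\rho+1}$.

Let $Q=1-\Delta/6$, where $\Delta$ is the Laplacian of the graph $O$. This is the transition matrix of a symmetric lazy random walk. By the Cheeger inequality with Dirichlet boundary conditions \cite{Do}, the restriction of $Q$ to any set of at most $\sqrt n$ vertices has norm at most an absolute constant $\theta<1$. Choose $R=C_2\rho$, with an absolute integer constant $C_2$, so that $3^{\rho+1}\theta^{2R}\le1/10$. We now fix $c_1$ so small that $4t(R+\rho)\le\frac15\log n$. Balls of radius $4t(R+\rho)$ then have at most $\sqrt n$ vertices.

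{\em A random bipartite graph.} Choose a vertex $v_x$ on each of the given cycles $x$. From it run two independent random walks of $R$ steps, and continue each by a shortest path to the centre of its endpoint. We call these the two {\em routes} of $x$. Form a bipartite graph on two copies of $P$, in which the edge $x$ joins the ends of its two routes.

For $x\ne y$, the probability that these edges have the same end on a given side is $B(v_x,v_y)$, where $B=Q^RYQ^R$. Along a cycle of the bipartite graph, the coincidences at different vertices involve different walks and are independent. So the expected number of cycles of length $g$ through the edge $x$ is at most $B^g(v_x,v_x)$. For $g\le2t$, this number involves only the ball of radius $4t(R+\rho)$ about $v_x$, and so it is at most $10^{-g}$. Thus the edge $x$ lies on a cycle of length $\le2t$ with probability less than $1/50$.

{\em Thinning.} Mark each cycle independently with probability $1/\ell$. Keep $x$ if it is marked, its routes meet no other marked cycle, and its edge lies on no cycle of length $\le2t$. The routes have at most $2(R+\rho+1)=O(\log\ell)$ vertices. So $x$ is kept with probability at least $1/(2\ell)$, and for some outcome we keep at least
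$$\kappa_\ell/(2\ell)>2j|P|$$
edges. Delete vertices of degree less than $j$, one after another. A nonempty graph remains. Split each of its vertices into vertices of degrees between $j$ and $2j$. This creates no short cycles, and the result is an $\ell$-scheme.

A route of a remaining cycle $x$ does not end on $x$, since routes of other remaining cycles end at the same point. So it leaves $x$ for the last time along some hair. Fix two hairs of $x$ which include these last exits for both routes. If $x$ and $y$ have a common vertex in the scheme, then the final parts of their routes to it contain a path of the required kind, with $r\le2(R+\rho)$. Since $R+\rho=O(\log\ell)$, we have $r+4\le s$ if $\ell_0$ is large.
\end{proof}

\section{The upper bound}\label{s:result}

\subsection{Blocks}

\begin{defn}
A {\em block} is one of the following, with any labelling of its legs.
\begin{itemize}
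\item[(a)] A connected fragment with $b\le\sqrt n$ vertices and more than $9b/8$ edges.
\item[(b)] A union of $\kappa_\ell$ cycles of length $\ell<\ell_0$, all of whose hairs are legs.
\item[(c)] A combination $\sum_\sigma X(\sigma)Z_\sigma$, where $X\in W(\G)$ for an $\ell$-scheme $\G$ with $\ell_0\le\ell\le30\log n$. Here $Z_\sigma$ is the union of $k$ cycles of length $\ell$, all of whose hairs are legs, with two fixed hairs on each cycle and the others placed according to $\sigma$. It is averaged over the orders of the hairs along the cycles.
\end{itemize}
\end{defn}

\begin{lem}\label{l:blocks}
There is a constant $c>0$ such that, for every $b\le2n$, the modules spanned by the blocks with $b$ vertices have total size at most $(C\sqrt n)^bn^{-cb}$.
\end{lem}

\begin{proof}
(a) A connected fragment with $b$ vertices and $e$ edges consists of a spanning tree and $a=e-b+1$ further edges. Up to sign and labelling, there are at most $C^b(9b^2)^a/a!\le C^bb^{e-b}$ of them. Each has $3b-2e$ legs. Their total size is at most
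$$\sum_{e>9b/8}C^bb^{e-b}(2N)^{3b-2e}\le(C\sqrt n)^b\sum_{e>9b/8}(b/n)^{e-b}\le(C\sqrt n)^bn^{-b/16},$$
where the value of $C$ changes from one expression to the next.

(b) Here $b=\ell k$ with $k=\kappa_\ell\ge n/(100\,\ell_0^3)$. By Lemma \ref{l:size}(ii), the size is at most
$$\bigl(e+e(2N)^\ell/k\bigr)^k\le(C\sqrt n)^bn^{-k/2}\le(C\sqrt n)^bn^{-b/(2\ell_0)},$$
where $e$ now denotes the base of the natural logarithm.

(c) Here $b=\ell k=m+2k$. A scheme on $k$ numbered edges is given by two partitions, so there are at most $k^{2k}\le n^{2k}$ schemes. By Lemma \ref{l:size}(iii) and Proposition \ref{p:many}, $\|W(\G)\|\le(C\sqrt n)^mn^{-5c_1m}$. The fixed hairs contribute a factor $(2N)^{2k}$. The total for given $\ell$ is at most $(C\sqrt n)^bn^{2k-5c_1m}$, and $5c_1m-2k\ge c_1b$ if $\ell_0$ is large.

In cases (b) and (c) there are at most $b$ values of $\ell$, which is absorbed by $C^b$.
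\end{proof}

\subsection{Extracting a block}

An element of $\J(v,\Lambda)$ {\em contains a block} if it is obtained from the disjoint union of a block and a fragment by joining some pairs of legs.

\begin{prop}\label{p:step}
If $v\le2n$ and the fragments in $\J(v,\Lambda)$ have excess at least $n/8$, then $\J(v,\Lambda)$ is spanned by elements containing a block.
\end{prop}

\begin{proof}
Otherwise there is a functional $w\ne0$ which vanishes on all such elements.

A {\em peeling} of a fragment $G$ is a sequence of disjoint, possibly empty, sets of vertices $J_1,Z_1,J_2,Z_2,\dots,J_{2n},Z_{2n}$, removed from $G$ in this order, with the following properties. The removal of $J_i$ deletes at most $\frac54|J_i|$ edges. The set $Z_i$ is the vertex set of $k_i\le\kappa_i$ disjoint cycles of length $i$. We write $O_i$ for the fragment which remains just after $J_i$ has been removed.

Among all fragments $G$ with $w(G)\ne0$ and all their peelings, choose one for which the sequence
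$$(|J_1|,k_1,|J_2|,k_2,\dots)$$
is lexicographically largest. Suppose that $k_i<\kappa_i$ for all $i<\ell$. Then the following hold.

(1) {\em $O_\ell$ is not empty.} Removing the sets $J_i$ does not lower the excess. The sets $Z_i$ with $i<\ell$ have fewer than $\sum n/(100\,i^2)<n/60$ vertices in all. So the excess of $O_\ell$ is at least $n/8-n/20>0$.

(2) {\em Every nonempty set $S$ of vertices of $O_\ell$ meets more than $\frac54|S|$ edges of $O_\ell$.} Otherwise we could add $S$ to $J_\ell$ and make all later sets empty.

(3) Substitute for $O_\ell$ in $G$ an arbitrary fragment with the same legs and the same number of vertices, and apply $w$. {\em The resulting functional $w_\ell$ has girth $\ge\ell$.} Indeed, if the new fragment has a cycle of length $i<\ell$, add this cycle to $Z_i$ and make all later sets empty. This is a peeling of the new graph with a larger sequence, so $w$ vanishes on that graph.

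By (2), a ball in $O_\ell$ which contains no cycle grows by a factor of at least $13/12$ when its radius increases by one. So $O_\ell$ has a cycle of length at most $30\log n$. As $w_\ell(O_\ell)\ne0$, it follows from (3) that $\ell\le30\log n$. Hence there is a first index $\ell\le30\log n$ with $k_\ell=\kappa_\ell$, and (1)--(3) hold for it.

Since $w(G)\ne0$, the fragment $G$ contains no block of type (a) or (b). Thus $\ell\ge\ell_0$, and every set $S$ of at most $\sqrt n$ vertices spans at most $\frac98|S|$ edges. By (2), the fragment $O=O_\ell$ satisfies the hypotheses of Proposition \ref{p:find}. Take the cycles, the fixed hairs and the scheme $\G$ given by that proposition, and put $F(\sigma)=w_\ell(O_\sigma)$. By (3) and Lemma \ref{l:two}, we have $F\in W(\G)$. Therefore $\sum_\sigma F(\sigma)Z_\sigma$ is a block of type (c). Substituting it for the chosen cycles in $G$ and applying $w$, we get
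$$\sum_\sigma F(\sigma)^2=0 .$$
But the value of $F$ at the original arrangement is $\pm w(G)\ne0$, a contradiction.
\end{proof}

\begin{thm}\label{th:main}
There is an absolute constant $\delta>0$ such that, for all sufficiently large $n$,
$$\dim\B_n\le n^{(1-\delta)n}\qquad\text{and}\qquad\dim\V_n\le n^{(1-\delta)n}.$$
\end{thm}

\begin{proof}
Consider the diagrams with $u$ univalent and $v=2n-u$ trivalent vertices. If $u\ge n/3$, then by \eqref{eq:loose} and Lemma \ref{l:size}(i) they span a space of dimension at most $C^nn^{5n/6}$.

Let $u<n/3$. The trivalent vertices span a fragment with at least $(3v-u)/2$ edges, so its excess is at least $n/2-3u/4>n/4$. Apply Proposition \ref{p:step}. In each resulting term, leave the block untouched and apply the proposition again to the remaining fragment. As long as the extracted blocks have fewer than $n/24$ vertices in all, the remaining fragment has excess at least $n/4-3n/24=n/8$, and we can continue.

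So our diagrams lie in the span of gluings of blocks with $b_1,b_2,\dots$ vertices, where $b=\sum b_i\ge n/24$, together with $v-b$ separate trivalent vertices and $u$ univalent ones. There are at most $4^n$ sequences $(b_i)$. By Lemma \ref{l:size}(i), Lemma \ref{l:blocks} and \eqref{eq:loose}, each of them contributes at most
$$C^nn^{(v-b)/2}\prod_i(C\sqrt n)^{b_i}n^{-cb_i}\le C^nn^{n-cn/24}$$
to the dimension. Summing over the sequences and over $u$ gives the first inequality, for any $\delta<\min(1/6,\,c/24)$. The second follows from \eqref{eq:VB} by summing over the degrees, after a slight decrease of $\delta$.
\end{proof}

\section{Links and homology spheres}\label{s:other}

The univalent vertices entered the proof only through the estimate \eqref{eq:loose}. This gives the same bound in other settings.

\begin{ex}
For links or string links with $q$ components, the weight systems of degree $n$ are functionals on Jacobi diagrams whose univalent vertices are coloured with $q$ colours \cite[Chapter 5]{CDM}. The colours multiply \eqref{eq:loose} by at most $q^{2n}$. So, for fixed $q$ and large $n$, the Vassiliev invariants of degree $\le n$ form a space of dimension at most $n^{(1-\delta)n}$, with $\delta$ independent of $q$.
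\end{ex}

\begin{ex}
The finite type invariants of integral homology spheres of order $\le3n$ in Ohtsuki's sense, modulo those of order $\le3n-3$, embed in the dual of the space of trivalent Jacobi diagrams with $2n$ vertices \cite{GO}. This is the case $u=0$ above. So their number is also at most $n^{(1-\delta)n}$ for large $n$.
\end{ex}

\begin{rem}
The constant $\delta$ is effective but very small, since it is of order $1/\ell_0$, and we have not tried to optimize it. The proof uses positivity in Section \ref{s:many} and does not apply in finite characteristic. A wide gap to the lower bound of \cite{Da} remains. In particular, we do not know whether $\dim\V_n=n^{o(n)}$.
\end{rem}

\end{document}
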